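\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\def\Gb{{\mathbf G}}
\def\Bb{{\mathbf B}}
\def\Cb{{\mathbf C}}
\def\Db{{\mathbf D}}
\def\Lb{{\mathbf L}}
\def\Tb{{\mathbf T}}
\def\Ub{{\mathbf U}}
\def\Vb{{\mathbf V}}
\def\Xb{{\mathbf X}}
\def\Yb{{\mathbf Y}}
\def\Zb{{\mathbf Z}}
\def\Xh{{\hat{\mathbf X}}}
\def\ss{{\mathbf s}}
\def\BC{{\mathcal B}}
\def\OC{{\mathcal O}}
\def\LC{{\mathcal L}}
\def\EC{{\mathcal E}}
\def\MC{{\mathcal M}}
\def\FM{{\mathbb F}}
\def\GM{{\mathbb G}}
\def\PM{{\mathbb P}}
\def\QM{{\mathbb Q}}
\def\fin{~${\scriptstyle\blacksquare}$}
\newcommand{\fact}[2]{\begin{equation}\label{#1}\parbox{0.86\textwidth}{\itshape #2}\end{equation}}
\newcommand{\step}[1]{\bigskip\noindent{\bfseries\itshape #1}}

\begin{document}

\title{On the simple connectedness of Deligne-Lusztig varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which smooth compactifications of Deligne-Lusztig varieties
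are simply connected. For a quasi-simple group, all the connected ones are,
with explicit exceptions in types ${}^2A_{2m}$, ${}^2B_2$, ${}^2G_2$ and
${}^2F_4$. We prove that all Deligne-Lusztig varieties are unirational when
the group has a rational cominuscule parabolic subgroup. In contrast, the
Coxeter surfaces of types $G_2$ and ${}^3D_4$ are simply connected and
supersingular, but carry only finitely many rational curves. So Shioda's
unirationality conjecture fails in every positive characteristic.
\end{abstract}

\maketitle

Let $\Gb$ be a quasi-simple algebraic group over an algebraic closure $k$ of
$\FM_p$ and let $F$ be a Steinberg endomorphism of $\Gb$. Fix an $F$-stable
Borel subgroup $\Bb$ and an $F$-stable maximal torus $\Tb\subset\Bb$. Let
$(W,S)$ be the Weyl group, $\BC$ the flag variety and $\OC(w)$ the
$\Gb$-orbit in $\BC\times\BC$ indexed by $w\in W$. Bonnaf\'e and Rouquier
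\cite{BoRo} showed that the Deligne-Lusztig variety
$$\Xb(w)=\{\Bb'\in\BC~|~(\Bb',F(\Bb'))\in\OC(w)\}$$
is irreducible exactly when $w$ has \emph{full support}, that is, lies in no
proper $F$-stable standard parabolic subgroup of $W$. We answer the next
question, which concerns the \'etale fundamental group.

In types ${}^2A_{2m}$, ${}^2B_2$, ${}^2G_2$ and ${}^2F_4$, there is a unique
$F$-orbit $\{s,t\}\subset S$ whose elements do not commute. The
Deligne-Lusztig curve $\Cb$ of the corresponding Levi subgroup is a Hermitian,
Suzuki or Ree curve, of positive genus. We call $w$ \emph{exceptional} if
$\Gb^F$ has one of these types and neither $sts\leqslant w$ nor
$tst\leqslant w$ holds in the Bruhat order.

\bigskip

\noindent{\bf Theorem A.}
{\it Let $w$ have full support and let $\Zb$ be a smooth projective variety
birational to $\Xb(w)$. Then $\Zb$ is simply connected if and only if $w$ is
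not exceptional. If $w$ is exceptional, there is a morphism $\Zb\to\Cb$ which
induces a split surjection on fundamental groups.}

\bigskip

\noindent{\bf Theorem B.}
{\it Assume that $\Gb^F$ has type $A_n$, $B_n$, $C_n$, $D_n$, $E_6$, $E_7$,
${}^2A_{2m-1}$ or ${}^2D_n$. For every $w\in W$, each irreducible component of
$\Xb(w)$ is dominated by a projective space through a purely inseparable
rational map.}

\bigskip

\noindent{\bf Theorem C.}
{\it Assume that $\Gb^F$ has type $G_2$ or ${}^3D_4$. Let $s_1$, $s_2$
represent the two $F$-orbits in $S$, with $s_2$ the central node in type
$D_4$. Let $\Zb$ be the smooth compactification of $\Xb(s_1s_2)$ constructed by
Deligne and Lusztig. Then:
\begin{itemize}
\item[(a)] $\Zb$ is simply connected;
\item[(b)] for $\ell\neq p$, the group $H^2(\Zb,\QM_\ell(1))$ is spanned by
classes of divisors;
\item[(c)] the only rational curves on $\Zb$ are the components of its
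boundary. In particular, $\Zb$ is not uniruled.
\end{itemize}}

\bigskip

A surface satisfying (b) is called supersingular. Shioda proved that unirational
surfaces are supersingular \cite{Sh1}, and conjectured the converse for simply
connected surfaces \cite{Sh2}. Church \cite{Ch} recently found a
counterexample, a product-quotient surface, for suitable primes $p$. Theorem C
gives counterexamples for every $p$, already over $\FM_p$. As far as we know,
this is new.

Connectedness was also proved by Lusztig and by Digne and Michel (see
\cite{BoRo}), and by G\"ortz \cite{Go}, who reduces it to a statement on unions
of curves. We follow the same plan one degree higher. We use the subsequences
of \cite{BoRo}, a Hodge index argument in the style of Nori \cite{No}, and the
simple connectedness of buildings. The last step rests on the optimality of
Deligne-Lusztig curves for Serre's explicit formulas \cite{Ha}, which Lauter
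\cite{La} used to study their abelian covers. Particular Deligne-Lusztig
varieties were known to be unirational, for instance Fermat surfaces
\cite{Sh1} and Frobenius incidence varieties \cite{Shi}. The bound on rational
curves in type $G_2$ is an instance of the classical use of a positive
cotangent bundle. For Betti numbers, canonical divisors, coherent cohomology
and Picard groups of these varieties, see \cite{Rod,GoSc,Wa,Ba}.

\smallskip

We shall prove Theorem A in terms of sequences. For
$\ss=(s_1,\dots,s_n)\in S^n$, put
$$\Xh(\ss)=\{(\Bb_1,\dots,\Bb_n)\in\BC^n~|~
(\Bb_i,\Bb_{i+1})\in\overline{\OC(s_i)}\text{ for }1\leqslant i\leqslant n\}.$$
Here and below, $\Bb_{i+n}=F(\Bb_i)$ and $s_{i+n}=F(s_i)$. This variety is
smooth and projective, of pure dimension $n$. The divisors
$\Db_i=\{\Bb_i=\Bb_{i+1}\}$ are smooth, and their union $\Db$ has normal
crossings. When $\ss$ is a reduced expression of $w$, the complement of $\Db$
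is $\Xb(w)$. See \cite[Lemma 9.11]{DeLu} and \cite[\S 2.3]{DiMiRo}.

Let $J(\ss)$ be the smallest $F$-stable subset of $S$ containing the $s_i$. We
call $\ss$ exceptional if $\Gb^F$ has one of the four types above and neither
$(s,t,s)$ nor $(t,s,t)$ is a subsequence of $\ss$.

\bigskip

\noindent{\bf Theorem A'.}
{\it Assume that $J(\ss)=S$. If $\ss$ is not exceptional, then $\Xh(\ss)$ is
simply connected. Otherwise, there is a morphism $\Xh(\ss)\to\Cb$ which induces
a split surjection on fundamental groups.}

\bigskip

\noindent{\sc Remark 1 - }
The fundamental group of a smooth projective variety is a birational invariant.
It is also unchanged by projective bundles and by universal homeomorphisms
\cite[IX, X, XI]{SGA1}. A rational map from a smooth variety to $\Cb$ is
everywhere defined. So Theorem A follows from Theorem A', applied to a reduced
expression.

Parabolic varieties are covered as well. With the notation of \cite{BoRo}, let
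$v$ be the longest element of $W_IwW_{F(I)}$. Then $\Xb(v)$ is open and dense
in a Zariski locally trivial bundle of flag varieties over $\Xb_I(w)$. So
Theorem A holds for $\Xb_I(w)$, with the condition placed on $v$, and these
varieties are unirational in the types of Theorem B.

\bigskip

\noindent{\sc Remark 2 - }
The types in Theorem B are those with an $F$-stable cominuscule parabolic
subgroup. Coxeter elements are exceptional in the four types of Theorem A. So
our three theorems decide the unirationality of all Coxeter varieties outside
types $F_4$, ${}^2E_6$ and $E_8$. We do not settle these three cases, and we do
not compute the whole fundamental group when $w$ is exceptional.

\bigskip

We now turn to the proofs. We may take $\Gb$ simply connected. To allow
induction, we also let $\Gb$ be one of its $F$-stable standard Levi subgroups
$\Lb_J$. Each $F$-orbit in $S$ is then either a set of commuting reflections
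or a pair of non-commuting ones. A \emph{cover} is a finite \'etale morphism.
It is \emph{split} if it is trivial over each connected component.

For $I\subset\{1,\dots,n\}$, the \emph{stratum}
$\Xh_I=\bigcap_{i\notin I}\Db_i$ is the variety attached to the subsequence
$(s_i)_{i\in I}$. In particular, $\Xh_\varnothing=\BC^F$ is the set of chambers
of the building of $\Gb^F$. We shall use three known facts.
\fact{comp}{Let $J=J(\ss)$. Each connected component of $\Xh(\ss)$ is
isomorphic to the variety $\Xh_{\Lb_J}(\ss)$ defined in $\Lb_J$, and meets
$\BC^F$ in a residue of type $J$.}
To see this, project to the variety of parabolic subgroups of type $J$. The
image consists of the $F$-stable ones, and the fibres are copies of
$\Xh_{\Lb_J}(\ss)$. They are connected by \cite{BoRo} if $\ss$ is reduced. The
general case follows, since a braid move is birational and deleting a repeated
consecutive letter gives a $\PM^1$-bundle.
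\fact{shift}{The shift
$(\Bb_1,\dots,\Bb_n)\mapsto(\Bb_2,\dots,\Bb_{n+1})$ is a universal
homeomorphism $\Xh(\ss)\to\Xh(s_2,\dots,s_{n+1})$. Exchanging two consecutive
commuting letters gives an isomorphism. Both operations respect strata.}
Indeed, the composite of $n$ shifts is $F$. The third fact is
\cite[Corollary 2.5]{Lu}:
\fact{opp}{If $\ss$ has exactly one letter in each $F$-orbit of $S$, then at
every point outside $\Db$ each $\Bb_i$ is opposite to all $F$-stable Borel
subgroups.}

\step{First step: projection to a Levi subgroup.}
Let $\Ub$ be the unipotent radical of the Borel subgroup opposite to $\Bb$, and
let $x_i:\GM_a\to\Ub$ be the root subgroup attached to $s_i$. Let
$\Xh^\circ(\ss)$ be the open subset where all the $\Bb_i$ lie in the big cell
$\Ub\cdot\Bb$. Then
$$\Xh^\circ(\ss)\simeq\{(u,a_1,\dots,a_n)\in\Ub\times\GM_a^n~|~
u^{-1}F(u)=x_1(a_1)\cdots x_n(a_n)\},$$
and $\Db_i$ is defined there by $a_i=0$.

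Let $J\subset S$ be $F$-stable, and let $\ss_J$ be the subsequence of letters
in $J$. Write $\Ub=\Vb\rtimes\Ub_J$, where $\Ub_J=\Ub\cap\Lb_J$ and $\Vb$ is
the unipotent radical of the parabolic subgroup $\Ub\Lb_J$. The projection
$vu_J\mapsto u_J$ commutes with $F$, and it kills $x_i$ if $s_i\notin J$. It
therefore induces a $\Vb^F$-invariant retraction
$$r_J:\Xh^\circ(\ss)\longrightarrow\Xh^\circ_{\Lb_J}(\ss_J).$$
The fibre of $r_J$ above a point is given by
\begin{equation}\label{fibre}
v^{-1}F(v)=\prod_{s_i\notin J}g_i\,x_i(a_i)\,g_i^{-1}\qquad(v\in\Vb),
\end{equation}
where the elements $g_i=u_J\prod_{j<i,\,s_j\in J}x_j(a_j)$ of $\Ub_J$ depend
only on that point.

Assume that $\ss$ is exceptional and $J(\ss)=S$, and take $J=\{s,t\}$. Then
$\ss_J$ has the form $(s,\dots,s,t,\dots,t)$ or $(t,\dots,t,s,\dots,s)$. Since
$F$ exchanges $s$ and $t$, shifts turn it into $(t,\dots,t)$. The first
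projection maps $\Xh_{\Lb_J}(t,\dots,t)$ to $\Cb=\Xh_{\Lb_J}(t)$, and is an
isomorphism on each one-dimensional stratum. Composing these maps with $r_J$
gives a rational map $\Xh(\ss)\dashrightarrow\Cb$, hence a morphism. It
restricts to a universal homeomorphism on a curve of $\Xh_{\Lb_J}(\ss_J)$. This
proves the second assertion of Theorem A'.

\step{Second step: the boundary.}
For a character $\lambda$ of $\Tb$, let $\LC(\lambda)$ be the associated line
bundle on $\BC$, normalized to be nef when $\lambda$ is dominant. Let $\alpha$
be a simple root and let $\Delta$ be the diagonal of
$\overline{\OC(s_\alpha)}$. On $\overline{\OC(s_\alpha)}$, we have
\begin{equation}\label{bundles}
\mathrm{pr}_2^*\LC(\lambda)\simeq\mathrm{pr}_1^*\LC(s_\alpha\lambda)\otimes
\OC(\langle\lambda,\alpha^\vee\rangle\Delta).
\end{equation}
We claim the following.
\fact{lefschetz}{If $n\geqslant2$, a cover of $\Xh(\ss)$ which splits over
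$\Db$ is split.}

\noindent{\it Proof of \eqref{lefschetz} -}
By \eqref{bundles}, the line bundle
$\Bb_1^*\LC(F^*\lambda-s_1\cdots s_n\lambda)$ is trivial outside $\Db$. The
endomorphism $F^*-s_1\cdots s_n$ is invertible over $\QM$. So every
$\Bb_1^*\LC(\lambda)$ is torsion outside $\Db$, and so is every
$\Bb_i^*\LC(\lambda)$, again by \eqref{bundles}. Hence some ample divisor $H$
is linearly equivalent to a divisor $A$ supported on $\Db$. We do not need $A$
to be effective.

Consider a connected cover of degree $d$ of a component of $\Xh(\ss)$, split
over $\Db$. The pullback of $A$ is a sum $A_1+\dots+A_d$ of divisors with
disjoint supports, each mapping isomorphically to $A$. Writing $H$ also for its
pullback, we get
$$A_j^2\cdot H^{n-2}=A_j\cdot H^{n-1}=A\cdot H^{n-1}>0,\qquad
A_i\cdot A_j\cdot H^{n-2}=0\quad(i\neq j).$$
The Hodge index theorem forces $d=1$.\fin

\step{Third step: surfaces.}
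Here $n=2$. We first treat letters in the same orbit.
\fact{ruled}{If $s_1$ and $s_2$ lie in the same $F$-orbit, restriction to
either of the two curve strata is an equivalence between categories of covers.}

\noindent{\it Proof of \eqref{ruled} -}
If $s_1=s_2$, the surface is a $\PM^1$-bundle over $\Xh(s_1)$, and both curves
are sections. If $s_2=F(s_1)$, one shift reduces us to that case. Otherwise the
orbit is commutative and $s_2=F^m(s_1)$ with $m\geqslant2$. A shift followed by
an exchange lowers $m$ by one, and we conclude by \eqref{shift}.\fin

\fact{surfaces}{If $n=2$, a cover of $\Xh(\ss)$ which splits over both curve
strata is split.}

\noindent{\it Proof of \eqref{surfaces} -}
By \eqref{comp} and \eqref{ruled}, we may assume that $S$ consists of two
$F$-orbits, represented by $s_1$ and $s_2$. The surface $\Zb=\Xh(\ss)$ is
connected. The dual graph of $\Db$ is the building of $\Gb^F$, a generalized
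$m$-gon. Let $J$ be the orbit of $s_1$, and let $\Gamma=\Xh_{\Lb_J}(s_1)$ be
the component of $\Xh_{\{1\}}$ through $\Bb$.

Blow up points outside $\Xh^\circ(\ss)$ to make $r_J$ a morphism
$r:\tilde\Zb\to\Gamma$. It has a section, so its fibres are connected. Let
$\Phi$ be the image in $\Zb$ of the fibre above $\Bb$. Outside $\Db$, the map
$r_J$ is defined, by \eqref{opp}, and $a_1\neq0$. Therefore $\Phi\subset\Db$.

The curves $v\Gamma$, for $v\in\Vb^F$, map onto $\Gamma$, so none of them lies
in $\Phi$. They are precisely the vertices of the building opposite to the
vertex $\Ub\Lb_J$. The other vertices form a ball of radius $m-1$ in a
bipartite graph of girth $2m$, hence a tree. So $\Phi$ is a point, or lies in a
tree of components of $\Db$.

Let $\Yb\to\Zb$ be a connected cover of degree $d$, split over each component
of $\Db$. It splits over that tree, so its pullback $\tilde\Yb\to\tilde\Zb$
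splits over $r^{-1}(\Bb)$. By proper base change, it splits over the
henselization of $\Gamma$ at $\Bb$, hence over the geometric generic fibre of
$r$. In the Stein factorization $\tilde\Yb\to\Gamma'\to\Gamma$, the irreducible
curve $\Gamma'$ therefore has separable degree $d$ over $\Gamma$. But $\Yb$
splits over $\Gamma$, so $\Gamma'\to\Gamma$ has a section. Thus $d=1$.\fin

\step{Fourth step: reduction to curves.}
We now remove the restriction on $n$.
\fact{curves}{A cover of $\Xh(\ss)$ which splits over all the curves
$\Xh_{\{i\}}$ is split.}

\noindent{\it Proof of \eqref{curves} -}
By \eqref{comp} and \eqref{surfaces}, we may assume that $J(\ss)=S$ and
$n\geqslant3$. By induction on $n$, the cover $\Yb$ splits over every proper
stratum.

Let $b$ and $b'$ be adjacent chambers, and choose $i$ such that $s_i$ lies in
the $F$-orbit given by their type of adjacency. They lie on the same component
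of $\Xh_{\{i\}}$, which yields a bijection $\Yb_b\to\Yb_{b'}$. This bijection
does not depend on $i$, because $\Yb$ splits over the surfaces $\Xh_{\{i,j\}}$.
For the same reason, the composite of these bijections along a closed gallery
in a residue of rank at most $2$ is the identity. By Tits' theorem that
buildings are simply $2$-connected \cite[Theorem 4.3]{Ron}, the same holds for
every closed gallery. So all the fibres $\Yb_b$ are identified with one set
$\Sigma$.

By \eqref{comp}, each component of a stratum meets $\BC^F$ in a residue, and
the chambers of this residue are joined by curve strata inside that component.
Hence each element of $\Sigma$ determines a section of $\Yb$ over each $\Db_i$,
and these sections agree on the intersections $\Db_i\cap\Db_j$. So $\Yb$ splits
over $\Db$, and \eqref{lefschetz} applies.\fin

\step{Last step: the Hermitian, Suzuki and Ree curves.}
Assume that $\ss$ is not exceptional. If the orbit of $s_i$ is commutative,
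the components of $\Xh_{\{i\}}$ are projective lines, so all covers split over
them. By \eqref{ruled}, a cover which splits over one curve stratum with letter
in $\{s,t\}$ splits over all of them. In view of \eqref{comp} and
\eqref{curves}, Theorem A' is reduced to the following assertion.
\fact{sts}{Let $S=\{s,t\}$, where $s$ and $t$ do not commute and are exchanged
by $F$. Every cover $\Yb$ of $\Xh(s,t,s)$ splits over the curve strata.}

\noindent{\it Proof of \eqref{sts} -}
The letters $s_1,s_2,s_3,\dots$ alternate between $s$ and $t$, and
$\Db_{i+3}=\Db_i$ as sets. For $i\geqslant2$, the flag $\Bb_{i-1}$ defines a
map $p_i:\Db_i\to\Xh(s_{i-1})$. Up to a universal homeomorphism, it is a
$\PM^1$-bundle, and it fixes each $b\in\BC^F$. So
$\Yb|_{\Db_i}=p_i^*E_i$ for a cover $E_i$ with fibres $(E_i)_b=\Yb_b$.

We have $p_{i+1}=F\circ p_i$ on the curve $\Db_i\cap\Db_{i+1}$, where $p_i$ is
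a universal homeomorphism. We also have $p_{i+3}=F\circ p_i$ on $\Db_i$. This
gives
$$E_i\simeq F^*E_{i+1}\qquad\text{and}\qquad E_i\simeq F^*E_{i+3},$$
by isomorphisms which induce the identity on every $\Yb_b$. Consequently
$$(F^2)^*E_i\simeq(F^3)^*E_{i+3}\simeq E_i,$$
again with the identity on every $\Yb_b$.

Now $F^2$ is the Frobenius endomorphism of the curve $\Cb=\Xh(s_{i-1})$ over a
finite field $\FM_Q$, and $\Cb(\FM_Q)=\BC^F$. So $E_i$ descends to a cover over
$\FM_Q$ in which all rational points split completely. Let $\Cb'$ be a
geometrically connected component, of degree $d$ over $\Cb$. It contains a
rational point, so it is defined over $\FM_Q$. We must show that $d=1$.

Let $g$ be the genus of $\Cb$, let $Q^{1/2}e^{\pm\sqrt{-1}\,\theta_j}$
($1\leqslant j\leqslant g$) be its Frobenius eigenvalues, and put
$N_m=|\Cb(\FM_{Q^m})|$. The second and third columns below are taken from
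\cite{Lu,Ha}.
$$\begin{array}{c|c|c|c}
\text{type}&\pm\theta_j&N_m=N_1\text{ for}&f(\theta),\text{ up to a positive scalar}\\
\hline
{}^2A_2&\pi&m\leqslant2&1+\cos\theta\\
{}^2B_2&\pm3\pi/4&m\leqslant3&(1+\sqrt2\cos\theta)^2\\
{}^2G_2&\pm\pi/2,\ \pm5\pi/6&m\leqslant5&\cos^2\theta\,(\sqrt3+2\cos\theta)^2
\end{array}$$
Normalize $f$ so that $f(\theta)=1+2\sum_{m\geqslant1}c_m\cos m\theta$. Then
$f\geqslant0$ and $f(\theta_j)=0$. Moreover $c_m\geqslant0$, and $N_m=N_1$
whenever $c_m\neq0$. Put $\Psi=\sum_mc_m(Q^{m/2}+Q^{-m/2})$. For any smooth
projective geometrically connected curve over $\FM_Q$, the trace formula gives
$$\sum_mc_mQ^{-m/2}N_m=g+\Psi-\sum_{j=1}^gf(\theta_j).$$
For $\Cb$, the right-hand side is $g+\Psi$. The curve $\Cb'$ has genus
$d(g-1)+1$ and has at least $dN_1$ points over each $\FM_{Q^m}$. Applying the
formula to it, we find
$$d(g+\Psi)\leqslant d(g-1)+1+\Psi,$$
that is, $(d-1)(\Psi+1)\leqslant0$. So $d=1$.\fin

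\medskip

This proves Theorems A and A', and part (a) of Theorem C.

\step{Proof of Theorem B: commutative radicals.}
In the listed types, there is a chain of $F$-stable subsets
$S=J_0\supset J_1\supset\dots\supset J_r=\varnothing$ such that the parabolic
subgroups of $\Lb_{J_i}$ of type $J_{i+1}$ have a vector group as unipotent
radical. To obtain it, remove $F$-orbits of cominuscule nodes according to
$$A_n\supset A_{n-1},\quad B_n\supset B_{n-1},\quad C_n\supset A_{n-1},\quad
D_n\supset A_{n-1},\quad E_7\supset E_6\supset D_5,$$
$${}^2D_n\supset{}^2D_{n-1},\qquad
{}^2A_{2m-1}\supset A_{m-1}\times A_{m-1},$$
where $F$ exchanges the last two factors.

Let $\Zb$ be the component of $\Xh(\ss)$ through $\Bb$. We show that $k(\Zb)$
has the same perfect closure as a purely transcendental extension of $k$. As
$k(\Zb)$ is finitely generated, this proves the theorem. By induction along the
chain, we may assume the result for $\Lb_J$, where $J=J_1$. Let $K$ be the
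function field of the component of $\Xh_{\Lb_J}(\ss_J)$ through $\Bb$.

Since $\Vb$ is commutative, equation \eqref{fibre} is additive in $(v,(a_i))$.
The fibre of $r_J$ over $K$ is therefore a closed subgroup of a vector group.
It is smooth, being \'etale over the affine space of the $a_i$. The part of it
lying in $\Zb$ is its identity component. Over the perfect closure of $K$, a
smooth connected unipotent group is isomorphic to an affine space. The result
follows.\fin

\step{Proof of Theorem C: supersingularity.}
From now on $\Zb=\Xh(s_1,s_2)$, and $F$ is a Frobenius endomorphism over
$\FM_q$. Let $J$ be the set of short simple roots in type $G_2$, and the set of
the three outer nodes in type $D_4$. Then $r_J$ maps an open subset of $\Zb$ to
a curve, with function field $K$. Its generic fibre is smooth and connected and
has a rational point, so it is geometrically connected.

The group $\Vb$ is graded by the coefficient of the simple root outside $J$. It
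has root coordinates $\bar v=(v_j)$ in degree $1$ and a single coordinate $y$
in degree $2$. By Chevalley's commutator formula, the group law is
$$(\bar v,y)(\bar v',y')=(\bar v+\bar v',\,y+y'+\mu(\bar v,\bar v')),$$
with $\mu$ bilinear. The map $F$ acts additively on $\bar v$. After rescaling
$y$, it sends $y$ to $y^q$ plus a quadratic form in the $v_j^q$. By
homogeneity, the right-hand side of \eqref{fibre} has coordinates $(ae,ca^2)$,
where $e$ and $c$ are defined over $K$. So \eqref{fibre} reads
$$F(\bar v)-\bar v=ae,\qquad
y^q-y=\text{a quadratic form in }(\bar v,F(\bar v),a).$$
The first equation defines a smooth connected one-dimensional unipotent group.
Over $\bar K$ it is isomorphic to $\GM_a$, so $\bar v$ and $a$ are additive
polynomials in a coordinate $\tau$. The geometric generic fibre is therefore a
curve
$$y^q-y=\sum_{i,j}c_{ij}\,\tau^{p^i+p^j}.$$

The Jacobian of its smooth completion is isogenous to the product of the
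Jacobians of its quotients of degree $p$ over the $\tau$-line. Each quotient
has an equation $z^p-z=\tau R(\tau)$ with $R$ additive. Over finite fields,
such curves are supersingular \cite{GeVl}, since the relevant exponential sums
are quadratic Gauss sums. The same holds over $\bar K$, because the Newton
polygon of a family is generically constant. So the Jacobian is isogenous over
$\bar K$ to $E^g$, where $E$ is a supersingular elliptic curve over $k$
\cite[Theorem 4.2]{Oo}.

After a finite extension of $K$, we thus obtain a smooth projective surface
$\Zb'$ with three morphisms:
\begin{itemize}
\item a generically finite morphism $h:\Zb'\to\Zb$;
\item a fibration $f:\Zb'\to B$ over a smooth projective curve;
\item a morphism $\varphi:\Zb'\to E^g$.
\end{itemize}
Over some affine open subset $B^\circ$ of $B$, the map $f$ is smooth and
$\varphi^*$ identifies $R^1f_*\QM_\ell$ with the constant sheaf $H^1(E^g)$. The
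Leray spectral sequence gives an exact sequence
$$0\to H^1(B^\circ)\otimes H^1(E^g)\to H^2(f^{-1}(B^\circ))\to\QM_\ell(-1).$$
A horizontal divisor has nonzero image in the last term. The weight $2$ part of
the first term is $H^1(B)\otimes H^1(E^g)$. The kernel of
$H^2(\Zb')\to H^2(f^{-1}(B^\circ))$ is spanned by components of fibres. Hence
$H^2(\Zb')$ is spanned by divisor classes and by the image of
$H^1(B)\otimes H^1(E^g)$.

The Frobenius eigenvalues on $H^2_c(\Xb(s_1s_2))$ are roots of unity times
half-integral powers of the order of the base field \cite{Lu}. The same is true
on $H^2(\Db)$. By purity, for a suitable finite field $\FM_Q$ over which
everything above is defined, the only eigenvalue on $H^2(\Zb)$ is $Q$.

By Tate's theorem \cite{Ta}, the generalized eigenspace for $Q$ in
$H^1(B)\otimes H^1(E^g)$ is spanned by divisor classes on $B\times E^g$. The
generalized eigenspace for $Q$ in $H^2(\Zb')$ is therefore spanned by divisor
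classes too. It contains $h^*H^2(\Zb)$, and $h_*h^*$ is multiplication by
$\deg h$. This proves (b).

\step{Proof of Theorem C: rational curves in type $G_2$.}
Let $C$ be the normalization of an irreducible curve of $\Zb$ not contained in
$\Db$, and let $g$ be its genus. We regard the $\Bb_i$ as maps $C\to\BC$. The
pair $(\Bb_1,\Bb_2)$ is birational onto its image, while $\Bb_3=F\circ\Bb_1$
has zero differential. So there is $i\in\{1,2\}$ with $d\Bb_i\neq0$ and
$d\Bb_{i+1}=0$.

Let $\alpha$ be the simple root of $s_i$. The maps $\Bb_i$ and $\Bb_{i+1}$ have
the same composite with the $\PM^1$-fibration of $\BC$ attached to $\alpha$,
whose relative tangent bundle is $\LC(\alpha)$. So $d\Bb_i$ is a nonzero map
$T_C\to\Bb_i^*\LC(\alpha)$, and
\begin{equation}\label{genus}
2-2g\leqslant\deg\Bb_i^*\LC(\alpha).
\end{equation}

Let $\alpha'$ be the other simple root, and let $\omega$, $\omega'$ be the
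fundamental weights. Write
$$\alpha=2\omega-m\omega',\qquad\alpha'=2\omega'-m'\omega,\qquad mm'=3.$$
Let $a\geqslant0$ and $b\geqslant0$ be the degrees of $\Bb_i^*\LC(\omega)$ and
$\Bb_i^*\LC(\omega')$. The corresponding degrees for $\Bb_{i+2}$ are $(qa,qb)$.
Those for $\Bb_{i+1}$ are therefore $(qa,b)$. Apply \eqref{bundles} to
$(\Bb_{i+1},\Bb_{i+2})$, with $\lambda=\omega'$. This pair does not lie in the
diagonal, so
$$qb\geqslant m'qa-b.$$
It follows that
$$\deg\Bb_i^*\LC(\alpha)=2a-mb\leqslant\Bigl(2-\frac{3q}{q+1}\Bigr)a
=-\frac{q-2}{q+1}\,a\leqslant0.$$
By \eqref{genus}, we get $g\geqslant1$.

\step{Proof of Theorem C: rational curves in type ${}^3D_4$.}
We describe flags in an $8$-dimensional quadratic space $V$. The node $s_1$
corresponds to singular lines, $s_2$ to totally singular planes, and the other
two nodes to the two families of totally singular $4$-spaces.

Let $y$ be the line of the flag $\Bb_1$. The two $4$-spaces of $\Bb_1$ are also
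those of $F(\Bb_1)$, so they are $F(y)$ and $F^2(y)$. Outside $\Db$, the plane
of $\Bb_1$ is $y+F^3(y)$, so $y$ determines the point of $\Zb$. By
\eqref{opp}, such a line $y$ lies in no $F$-stable totally singular plane.

Suppose that a rational curve meets $\Zb\setminus\Db$. It gives a line
subbundle $y\simeq\OC(-a)$ of $V\otimes\OC_{\PM^1}$, with $a>0$. Let
$\sigma:\PM^1\to\PM^1$ be the map $z\mapsto z^p$. If the map $y$ factors
through $\sigma$, the factor satisfies the same incidence conditions. So we may
assume that it does not.

The subbundle $\EC=F(y)\cap F^2(y)$ has rank $3$, contains $y$, and is a
pullback under $\sigma$. The highest weight of its determinant is the sum of
the two spin weights, so
$$\deg\EC^\vee=(q+q^2)a.$$
Let $\MC=\sigma^*\MC_0$ be the smallest subbundle which is a pullback under
$\sigma$ and contains $y$. Then $\MC\subset\EC$, and the rank $\rho$ of $\MC$
is $2$ or $3$. By minimality, $\MC_0^\vee$ embeds in
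$$\sigma_*\OC(a)=\bigoplus_{j=0}^{p-1}\OC\bigl(\lfloor(a-j)/p\rfloor\bigr).$$
All summands have degree at most $a/p$, with equality for at most one of them.
Therefore
\begin{equation}\label{slope}
\deg\MC^\vee<\rho a.
\end{equation}

If $\rho=3$, then $\MC=\EC$, and \eqref{slope} gives $q+q^2<3$, which is false.
So $\MC$ is a family of totally singular planes incident with $y$, $F(y)$ and
$F^2(y)$. Then $F(\MC)$ is incident with $F(y)$ and $F^2(y)$, so it also lies
in $\EC$. It differs from $\MC$, since otherwise $y$ would lie in an $F$-stable
plane.

The map $\MC\oplus F(\MC)\to\EC$ is thus generically surjective. Its kernel is
a subsheaf of a trivial bundle, so it has degree at most $0$. Hence
$$(1+q)\deg\MC^\vee\geqslant\deg\EC^\vee=(q+q^2)a.$$
This gives $\deg\MC^\vee\geqslant qa\geqslant2a$, contradicting \eqref{slope}.

\medskip

In both types, the components of $\Db$ are projective lines. This proves (c)
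and completes the proof of Theorem C.\fin

\begin{thebibliography}{DiMiRo}

\bibitem[Ba]{Ba} E.~Barinaga, {\em On the Picard group of Deligne-Lusztig
varieties}, preprint (2026), {\tt arXiv:2611.35753}.

\bibitem[BoRo]{BoRo} C.~Bonnaf\'e and R.~Rouquier, {\em On the irreducibility
of Deligne-Lusztig varieties}, C. R. Math. Acad. Sci. Paris {\bf 343} (2006),
37--39.

\bibitem[Ch]{Ch} B.~Church, {\em Obstructions to unirationality for
product-quotient surfaces over $\overline{\FM}_p$}, preprint (2025).

\bibitem[DeLu]{DeLu} P.~Deligne and G.~Lusztig, {\em Representations of
reductive groups over finite fields}, Ann. of Math. {\bf 103} (1976), 103--161.

\bibitem[DiMiRo]{DiMiRo} F.~Digne, J.~Michel and R.~Rouquier, {\em Cohomologie
des vari\'et\'es de Deligne-Lusztig}, Adv. Math. {\bf 209} (2007), 749--822.

\bibitem[GeVl]{GeVl} G.~van der Geer and M.~van der Vlugt, {\em Reed-Muller
codes and supersingular curves. I}, Compositio Math. {\bf 84} (1992), 333--367.

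\bibitem[Go]{Go} U.~G\"ortz, {\em On the connectedness of Deligne-Lusztig
varieties}, Represent. Theory {\bf 13} (2009), 1--7.

\bibitem[GoSc]{GoSc} U.~G\"ortz and S.~Schr\"oer, {\em Deligne-Lusztig
varieties whose canonical divisors have negativity}, preprint (2026),
{\tt arXiv:2605.02522}.

\bibitem[Ha]{Ha} J.~P.~Hansen, {\em Deligne-Lusztig varieties and group codes},
in Coding theory and algebraic geometry, Lecture Notes in Math. {\bf 1518},
Springer, 1992, 63--81.

\bibitem[La]{La} K.~Lauter, {\em Deligne-Lusztig curves as ray class fields},
Manuscripta Math. {\bf 98} (1999), 87--96.

\bibitem[Lu]{Lu} G.~Lusztig, {\em Coxeter orbits and eigenspaces of Frobenius},
Invent. Math. {\bf 38} (1976), 101--159.

\bibitem[No]{No} M.~Nori, {\em Zariski's conjecture and related problems},
Ann. Sci. \'Ecole Norm. Sup. {\bf 16} (1983), 305--344.

\bibitem[Oo]{Oo} F.~Oort, {\em Subvarieties of moduli spaces}, Invent. Math.
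{\bf 24} (1974), 95--119.

\bibitem[Rod]{Rod} F.~Rodier, {\em Nombre de points des surfaces de Deligne et
Lusztig}, J. Algebra {\bf 227} (2000), 706--766.

\bibitem[Ron]{Ron} M.~Ronan, {\em Lectures on buildings}, Academic Press, 1989.

\bibitem[SGA1]{SGA1} A.~Grothendieck, {\em Rev\^etements \'etales et groupe
fondamental}, Lecture Notes in Math. {\bf 224}, Springer, 1971.

\bibitem[Shi]{Shi} I.~Shimada, {\em On Frobenius incidence varieties of linear
subspaces over finite fields}, Finite Fields Appl. {\bf 18} (2012), 337--361.

\bibitem[Sh1]{Sh1} T.~Shioda, {\em An example of unirational surfaces in
characteristic $p$}, Math. Ann. {\bf 211} (1974), 233--236.

\bibitem[Sh2]{Sh2} T.~Shioda, {\em Some results on unirationality of algebraic
surfaces}, Math. Ann. {\bf 230} (1977), 153--168.

\bibitem[Ta]{Ta} J.~Tate, {\em Endomorphisms of abelian varieties over finite
fields}, Invent. Math. {\bf 2} (1966), 134--144.

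\bibitem[Wa]{Wa} Y.~Wang, {\em Geometry and cohomology of compactified
Deligne-Lusztig varieties}, preprint (2024), {\tt arXiv:2403.00979}.

\end{thebibliography}
\end{document}
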